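\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{Mth}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Dal}{\mathfrak D_\alpha}
\newcommand{\al}{\alpha}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Interpolation in Dirichlet-type spaces on the polydisk]{The theorems of Pick, Sarason and Carleson for Dirichlet-type spaces on the polydisk}
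\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Pick's interpolation theorem and Sarason's commutant lifting theorem hold, up to a constant, for the Dirichlet space of the polydisk in every dimension. We also characterize the interpolating sequences for this space and for its multipliers: they are the weakly separated sequences that satisfy the Carleson measure condition. The results hold for the Dirichlet-type spaces $\Dal(\DD^n)$ with $1-1/n<\al\le1$, and fail for $\al<1-1/n$. The main step writes a vector-valued function as a multiplier times a cyclic function, with control of both norms. Its proof uses percolation on trees.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Three classical theorems describe interpolation by bounded analytic functions in the unit disk $\DD$. Pick \cite{Pick} showed that the values $y_i$ are taken at the points $z_i$ by an analytic function bounded by one exactly when the matrix
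\[
\left(\frac{1-y_i\bar y_j}{1-z_i\bar z_j}\right)
\]
is positive semidefinite. Carleson \cite{Car} found the sequences on which all bounded data can be interpolated. Sarason \cite{Sar} showed that Pick's theorem is a special case of a lifting theorem for operators that commute with a compression of the shift on $H^2(\DD)$. His proof rests on the factorization of a Hardy space function into an inner function and an outer, that is cyclic, one.

In this paper we prove versions of all three theorems for the Dirichlet space of the polydisk $\DD^n$. For $\al\in\RR$, the \emph{Dirichlet-type space} $\Dal=\Dal(\DD^n)$ consists of the holomorphic functions $f(z)=\sum_k a_kz^k$ on $\DD^n$ with
\[
\|f\|_\al^2=\sum_{k_1,\dots,k_n\ge0}(k_1+1)^\al\cdots(k_n+1)^\al|a_k|^2<\infty .
\]
The values $\al=0$ and $\al=1$ give the Hardy and Dirichlet spaces. The reproducing kernel of $\Dal$ is
\[
K(z,\zeta)=K_\zeta(z)=\prod_{j=1}^n\sum_{k=0}^\infty\frac{(z_j\bar\zeta_j)^k}{(k+1)^\al}.
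\]
A function $\phi$ is a \emph{multiplier} if $g\mapsto\phi g$ is bounded on $\Dal$, and $\|\phi\|_M$ denotes the norm of this operator. The \emph{shifts} are the multiplications by $z_1,\dots,z_n$, and an \emph{invariant subspace} is a closed subspace invariant under all of them. We write $[f]$ for the invariant subspace generated by $f$, and call $f$ \emph{cyclic} if $[f]=\Dal$.

\subsection{Interpolation and cyclic vectors}
Let $Z$ be a sequence of distinct points of $\DD^n$, and put $e_\lambda=K_\lambda/\|K_\lambda\|_\al$. We call $Z$ \emph{interpolating for the multipliers} if every bounded function on $Z$ is the restriction of a multiplier. We call it \emph{interpolating for $\Dal$} if $f\mapsto(\langle f,e_\lambda\rangle)_{\lambda\in Z}$ maps $\Dal$ boundedly onto $\ell^2(Z)$, or equivalently if $(e_\lambda)$ is a Riesz sequence. The sequence is \emph{weakly separated} if
\[
\sup_{\lambda\neq\lambda'}|\langle e_\lambda,e_{\lambda'}\rangle|<1,
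\]
and it satisfies the \emph{Carleson condition} if
\[
\sum_{\lambda\in Z}\frac{|f(\lambda)|^2}{K(\lambda,\lambda)}\le C\|f\|_\al^2,\qquad f\in\Dal .
\]

In one variable, Agler proved that Pick's theorem holds for the Dirichlet space (see \cite{AMBook}). Marshall and Sundberg \cite{MS} and Bishop \cite{Bis} characterized its interpolating sequences. These results are now part of the theory of \emph{complete Pick spaces}, in which the matrix-valued Pick theorem holds exactly. For such spaces, commutant lifting is due to Ball, Trent and Vinnikov \cite{BTV}, and the description of interpolating sequences to Aleman, Hartz, McCarthy and Richter \cite{AHMR19}.

That theory does not cover the polydisk. For $H^\infty(\DD^2)$ a single kernel is not enough. Agler's solution of Pick's problem \cite{AMBook} and the description of interpolating sequences in \cite{AM01} use an infinite family of kernels, and the direct analogue of Carleson's theorem is false \cite{BCL}. For the Dirichlet space of the polydisk, the Carleson measures were found by Arcozzi, Mozolyako, Perfekt and Sarfatti \cite{AMPS} when $n=2$, by Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite{MPVZ} when $n=3$, and recently by Paparizos and Psaromiligkos \cite{PP} for all $n$. To our knowledge, the three interpolation problems have been open for every $n\ge2$.

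We approach them through cyclic vectors. B\'en\'eteau, Knese, Kosi\'nski, Liaw, Seco and Sola \cite{BKKLSS} determined the cyclic polynomials in $\Dal(\DD^2)$, and showed that boundary zeros of polynomials begin to obstruct cyclicity when $\al$ exceeds $1/2$. We show that in this same range cyclic functions are plentiful enough to take over the role of outer functions.

\subsection{Main result and plan of the paper}

\begin{Mth}[Interpolation in the polydisk]
Let $n\ge1$ and $1-1/n<\al\le1$. There is a constant $C=C(n,\al)$ for which the following hold.
\begin{enumerate}
\item Let $Z\subset\DD^n$ and $y\colon Z\to\CC$. If the kernel
\[
\bigl(1-y(z)\overline{y(\zeta)}\bigr)K(z,\zeta)
\]
is positive semidefinite on $Z$, then $y$ is the restriction of a multiplier $\phi$ with $\|\phi\|_M\le C$.
\item Let $\cM\subset\Dal$ be an invariant subspace, and let $X$ be a bounded operator on $\cM^\perp$ that commutes with the compressions of the shifts. Then $X$ is the compression of a multiplier $\phi$ with $\|\phi\|_M\le C\|X\|$.
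\item For a sequence $Z\subset\DD^n$, the following are equivalent:
\begin{enumerate}
\item $Z$ is interpolating for the multipliers;
\item $Z$ is interpolating for $\Dal$;
\item $Z$ is weakly separated and satisfies the Carleson condition.
\end{enumerate}
\end{enumerate}
If $\al<1-1/n$, then each of the three statements is false.
\end{Mth}

The positivity condition in (1) is necessary for an interpolant of norm at most one. Thus a single Pick matrix determines the least norm of an interpolating multiplier, up to a factor that does not depend on the points or on their number. Since $K$ is a product, weak separation means that any two points are uniformly separated, in the one-variable sense, in at least one coordinate. Combined with \cite{AMPS,MPVZ,PP}, item (3) therefore describes the interpolating sequences of the Dirichlet space geometrically. Our proofs do not use those Carleson measure theorems.

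For $\al>1$ the space $\Dal$ is an algebra, and (1) and (2) are immediate. We do not settle the endpoint $\al=1-1/n$ when $n\ge2$. We prove lifting for column-valued multipliers, and leave the matrix-valued case open.

Section \ref{prelim} collects facts about multipliers, majorants with positive real part, and percolation. In Section \ref{factor} we show that a tuple of functions in $\Dal$ is a column multiplier times one cyclic function, with bounds independent of the length of the tuple. The idea is that $\|\cdot\|_\al^2$ is comparable to the mean square of a random seminorm that behaves like a Banach algebra norm. Section \ref{lifting} proves (1) and (2). Section \ref{sequences} proves (3) and the failure for small $\al$. In Section \ref{cyclic} we return to cyclic vectors, and prove among other things a converse to the capacity obstruction used in \cite{BCLSS,BKKLSS}.

\section{Preliminaries}\label{prelim}

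Unless stated otherwise, $1-1/n<\al\le1$. The constants implied by $\lesssim$ and $\asymp$ depend only on $n$ and $\al$.

\subsection{Function space properties}\label{spaces}
For a Hilbert space $\cE$ with norm $|\cdot|$, we regard $\Dal\otimes\cE$ as a space of $\cE$-valued functions. Let $[n]=\{1,\dots,n\}$. For $S\subset[n]$, write $z_S=(z_j)_{j\in S}$ and
\[
\partial_S=\prod_{j\in S}\frac{\partial}{\partial z_j},\qquad
dm_S=\prod_{j\in S}(1-|z_j|^2)^{1-\al}dA(z_j),\qquad
N_SF=\sum_{A\subset S}|\partial_AF|,
\]
where $dA$ is area measure. We put $m=m_{[n]}$ and $N=N_{[n]}$. Integrals and suprema over an empty set of variables are omitted.

Since $\int_\DD|z|^{2k}(1-|z|^2)^{1-\al}dA\asymp(k+1)^{\al-2}$, orthogonality of the monomials gives
\begin{equation}\label{norm}
\|F\|_\al^2\asymp\sum_{A\subset[n]}\int_{\DD^n}|\partial_AF|^2\,dm\asymp\int_{\DD^n}(NF)^2\,dm .
\end{equation}
Using this also in the variables outside $S$, we get
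\begin{equation}\label{fubini}
\int_{\DD^S}\|\partial_AF(z_S,\cdot)\|_\al^2\,dm_S\lesssim\|F\|_\al^2,\qquad A\subset S .
\end{equation}

An $\cE$-valued function $\Phi$ is a multiplier if $g\mapsto g\Phi$ is bounded from $\Dal$ to $\Dal\otimes\cE$, and we again write $\|\Phi\|_M$ for the norm. Equivalently, $(c^2I-\Phi(z)\Phi(\zeta)^*)K(z,\zeta)$ is positive semidefinite for some $c\ge0$, the least such $c$ being $\|\Phi\|_M$. Restricting this kernel shows that each slice $\Phi(z_S,\cdot)$ is a multiplier in the remaining variables, of no larger norm.

The Fej\'er means $p_k$ of a scalar multiplier $\phi$ are averages of rotations of $\phi$, so $\|p_k\|_M\le\|\phi\|_M$. Hence $p_kh\to\phi h$ weakly for all $h\in\Dal\otimes\cE$. It follows that invariant subspaces of $\Dal\otimes\cE$ are invariant under scalar multipliers. Likewise, a bounded operator between quotients of such spaces that intertwines the shifts also intertwines all scalar multipliers.

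The next lemma is a column-row property. For the Dirichlet space of the disk it is due to Trent \cite{Tre}.

\begin{lem}\label{colrow}
If $\Phi=(\phi_i)$ is an $\ell^2$-valued multiplier and $\|\theta_i\|_M\le1$ for all $i$, then $\|\sum_i\theta_i\phi_i^2\|_M\lesssim\|\Phi\|_M^2$.
\end{lem}

\begin{proof}
For $h\in\Dal$ and disjoint $A,B\subset[n]$, the product rule gives
\[
(\partial_A\Phi)(\partial_Bh)=\sum_{A'\subset A}(-1)^{|A'|}\partial_{A\setminus A'}\bigl(\Phi\,\partial_{B\cup A'}h\bigr).
\]
In each term, freeze the variables in $S=B\cup A'$. By \eqref{norm} and the remark on slices, the integral of its squared norm over the other variables is $\lesssim\|\Phi\|_M^2\|\partial_Sh(z_S,\cdot)\|_\al^2$. By \eqref{fubini},
\[
\int_{\DD^n}|\partial_A\Phi|^2|\partial_Bh|^2\,dm\lesssim\|\Phi\|_M^2\|h\|_\al^2 .
\]
Summing over components, we get the same bound for $h=(h_i)\in\Dal\otimes\ell^2$. The product rule and the Cauchy--Schwarz inequality now give $\|\sum\phi_ih_i\|_\al\lesssim\|\Phi\|_M\|h\|_\al$. Take $h_i=\theta_i\phi_ig$ with $g\in\Dal$.
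\end{proof}

\subsection{Majorants with positive real part}
As in \cite{AMPS,MPVZ}, we pass to an equivalent kernel with values in a sector. For $z,\zeta\in\DD$, let
\[
\kappa(z,\zeta)=\begin{cases}(1-z\bar\zeta)^{\al-1},&\al<1,\\[2pt] 2n+1+\log\dfrac1{1-z\bar\zeta},&\al=1,\end{cases}
\]
and on $\DD^n$ put $L(z,\zeta)=L_\zeta(z)=\prod_j\kappa(z_j,\zeta_j)$. The Taylor coefficients of $\kappa$ are comparable to $(k+1)^{-\al}$, so $L$ is the reproducing kernel for an equivalent norm $\|\cdot\|_*$ on $\Dal$. We have $|\arg L|\le n(1-\al)\pi/2<\pi/2$ when $\al<1$, and $|\arg L|\le\pi/4$ when $\al=1$. Therefore
\begin{equation}\label{sector}
|L(z,\zeta)|\lesssim\re L(z,\zeta).
\end{equation}
The hypothesis $\al>1-1/n$ enters the proofs only through \eqref{sector}.

\begin{lem}\label{majorant}
Let $v\colon\DD^n\to[0,\infty)$, and suppose that
\[
\sum_z\mu_zv(z)\le B\Bigl(\sum_{z,\zeta}\mu_z\mu_\zeta|L(z,\zeta)|\Bigr)^{1/2}
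\]
for all finitely supported $\mu\colon\DD^n\to[0,\infty)$. Then there is $V\in\Dal$ with $\re V\ge v$ on $\DD^n$ and $\|V\|_\al\lesssim B$.
\end{lem}

\begin{proof}
By weak compactness, it suffices to obtain $\re V\ge v$ on a given finite set $Z$, with a uniform bound on the norm. The functions $L_z$ are linearly independent, so
\[
2\sum_{z\in Z}\mu_zv(z)-\Bigl\|\sum_{z\in Z}\mu_zL_z\Bigr\|_*^2
\]
attains a maximum over $\mu\in[0,\infty)^Z$. Let $V=\sum\mu_zL_z$ for a maximizer $\mu$. Increasing one $\mu_z$ shows that $\re V(z)\ge v(z)$. Scaling $\mu$ shows that $\|V\|_*^2=\sum\mu_zv(z)$. By the hypothesis and \eqref{sector}, the last sum is $\lesssim B\|V\|_*$.
\end{proof}

\subsection{Percolation on the dyadic tree}
Identify the circle $\TT$ with $[0,2\pi)$. Let $\cT$ be the tree of half-open dyadic arcs, with length normalized by $|\TT|=1$. We write $Q\wedge Q'$ for the smallest arc of $\cT$ containing $Q$ and $Q'$, and put
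\[
w(Q)=|Q|^{\al-1},\qquad W(Q)=\sum_{Q'\supset Q}w(Q').
\]
Declare each arc $Q\ne\TT$ \emph{open} with probability $W(\widehat Q)/W(Q)$, independently of the others, where $\widehat Q$ is the parent of $Q$. The root $\TT$ is always open. Let $\cR$ be the random set of arcs $Q$ such that every $Q'\supset Q$ is open. Since $W(\TT)=1$,
\begin{equation}\label{probs}
\PP(Q\in\cR)=\frac1{W(Q)},\qquad \PP(Q,Q'\in\cR)=\frac{W(Q\wedge Q')}{W(Q)W(Q')}.
\end{equation}

Let $\cR_1,\dots,\cR_n$ be independent copies of $\cR$. For $d\le n$ and $a\colon\cT^d\to[0,\infty)$, set
\[
Ia(Q)=\sum_{Q_1'\supset Q_1,\dots,Q_d'\supset Q_d}a(Q'),\qquad
\|a\|^2=\sum_{Q\in\cT^d}\frac{a(Q)^2}{w(Q_1)\cdots w(Q_d)}.
\]

\begin{lem}\label{treemax}
We have $\EE\sup\{Ia(Q)^2: Q\in\cR_1\times\dots\times\cR_d\}\le32^d\|a\|^2$.
\end{lem}

The weak-type bound \eqref{weak} below is Lyons's estimate of hitting probability by capacity \cite{Lyo}, and we prove it as in \cite{BPP}. The passage to the strong type is Maz'ya's truncation argument. For the relation between product capacities and products of random sets, see also \cite{FS}.

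\begin{proof}
Let $d=1$. By monotone convergence we may assume that $a$ has finite support. We first show that
\begin{equation}\label{weak}
P:=\PP\Bigl(\sup_{\cR}Ia\ge t\Bigr)\le2t^{-2}\|a\|^2,\qquad t>0 .
\end{equation}
List the maximal arcs with $Ia\ge t$ from left to right as $J_1,\dots,J_r$. Let $p_i$ be the probability that $J_i$ is the first of them to belong to $\cR$, so that $P=\sum p_i$. This event depends only on the arcs that contain one of $J_1,\dots,J_i$. If $j\ge i$, an arc $Q$ with $J_j\subset Q\subsetneq J_i\wedge J_j$ contains none of these. Conditionally on the event, $J_j$ therefore belongs to $\cR$ with probability $W(J_i\wedge J_j)/W(J_j)$. Comparing with \eqref{probs}, we find that
\[
\sum_{i\le j}p_iW(J_i\wedge J_j)=1,\qquad 1\le j\le r .
\]
With $p(Q)=\sum_{J_i\subset Q}p_i$, it follows that
\[
\sum_Qw(Q)p(Q)^2=\sum_{i,j}p_ip_jW(J_i\wedge J_j)\le2P .
\]
Thus $tP\le\sum_ip_iIa(J_i)=\sum_Qa(Q)p(Q)\le\|a\|\sqrt{2P}$, which gives \eqref{weak}.

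For $k\in\mathbb Z$, let $\tau_k(t)=\min\{(t-2^k)_+,2^k\}$ and
\[
a_k(Q)=\tau_k(Ia(Q))-\tau_k(Ia(Q)-a(Q))\ge0 .
\]
Then $Ia_k=\tau_k(Ia)$ and $\sum_ka_k=a$, so that $\sum_k\|a_k\|^2\le\|a\|^2$. Since $Ia_k=2^k$ wherever $Ia\ge2^{k+1}$, the bound \eqref{weak} yields
\[
\EE\sup_\cR(Ia)^2\le\sum_k4^{k+2}\,\PP\Bigl(\sup_\cR Ia\ge2^{k+1}\Bigr)\le32\sum_k\|a_k\|^2\le32\|a\|^2 .
\]

For $d>1$, let $b(Q_1)$ be the supremum of $I[a(Q_1,\cdot)]$ over $\cR_2\times\dots\times\cR_d$. The function $b$ is independent of $\cR_1$, and the supremum in the lemma is at most $\sup_{\cR_1}(Ib)^2$. Its expectation is therefore at most $32\,\EE\|b\|^2$, and induction finishes the proof.
\end{proof}

\section{Factoring out a cyclic function}\label{factor}

The following theorem replaces inner-outer factorization. For complete Pick spaces, factorizations of this kind are due to Aleman, Hartz, McCarthy and Richter \cite{AHMR17}, and to Jury and Martin \cite{JM}. Their proofs start from the complete Pick property, whereas we will deduce a Pick theorem from the factorization.

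\begin{thm}\label{factorthm}
Let $F=(f_1,\dots,f_r)\in\Dal\otimes\CC^r$ be nonzero. There is a zero-free $V\in\Dal$ with the following properties, all constants being independent of $r$.
\begin{enumerate}
\item $\|V\|_\al\lesssim\|F\|_\al$, and $\re V\ge|F|$ on $\DD^n$.
\item $\|F/V\|_M\lesssim1$, and $1/V$ is a multiplier.
\item Let $U=(F,V)$. Let $\Theta$ be a holomorphic map from a neighborhood of $U(\DD^n)$ into a Euclidean space, whose derivatives, as multilinear maps, satisfy
\[
\|\Theta^{(k)}(U(z))\|\le B|V(z)|^{-k},\qquad z\in\DD^n,\quad 0\le k\le n .
\]
Then $\|\Theta\circ U\|_M\lesssim B$.
\end{enumerate}
\end{thm}

By (2), the constant $1=V^{-1}V$ lies in $[V]$ and in $[1/V]$. So both $V$ and $1/V$ are cyclic.

For the proof, we move the random trees to the polydisk. The boxes
\[
\Delta_Q=\{\rho e^{it}: e^{it}\in Q,\ 1-|Q|\le\rho<1-|Q|/2\},\qquad Q\in\cT,
\]
partition $\DD$. For $z\in\DD$, let $Q(z)$ be the arc with $z\in\Delta_{Q(z)}$, and define
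\[
R_j=\bigcup_{Q\in\cR_j}\Delta_Q,\qquad \xi_j(z)=W(Q(z))\,\mathbf 1_{R_j}(z).
\]
Put $R_S=\prod_{j\in S}R_j$ and $\xi_S(z_S)=\prod_{j\in S}\xi_j(z_j)$, and write $R$ and $\xi$ when $S=[n]$. The set $R$ always contains the origin.

If $z,\zeta\in\DD$ and $Q=Q(z)\wedge Q(\zeta)$, then $|1-z\bar\zeta|\lesssim|Q|$. Also $W(Q)\asymp|Q|^{\al-1}$ for $\al<1$, and $W(Q)=1+\log_2(1/|Q|)$ for $\al=1$. In both cases $W(Q)\lesssim|\kappa(z,\zeta)|$. By \eqref{probs} and independence,
\begin{equation}\label{moments}
\EE\,\xi(z)=1,\qquad \EE[\xi(z)\xi(\zeta)]\lesssim|L(z,\zeta)|,\qquad z,\zeta\in\DD^n .
\end{equation}

For a vector-valued holomorphic function $F$, we now define a random seminorm by
\[
G(F)=\sum_{S\subset[n]}G_S(F),\qquad
G_S(F)^2=\int_{\DD^S}\ \sup_{z_{S^c}\in R_{S^c}}\bigl(N_SF(z)\bigr)^2\,\xi_S(z_S)\,dm_S .
\]
In particular $G(F)\ge G_\varnothing(F)=\sup_R|F|$. By Minkowski's inequality, $G$ is countably subadditive on series that converge in $\Dal$.

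\begin{prop}\label{random}
The seminorm $G$ has the following properties.
\begin{enumerate}
\item $\EE\,G(F)^2\lesssim\|F\|_\al^2$.
\item If $[n]$ is the disjoint union of $S_0,\dots,S_k$, some of which may be empty, then
\[
\int_{\DD^n}\prod_{i=0}^k(N_{S_i}F_i)^2\,\xi\,dm\le\prod_{i=0}^kG(F_i)^2 .
\]
\item There is $C_0=C_0(n,\al)$ such that for each $F\in\Dal\otimes\CC^r$ some scalar $V\in\Dal$ satisfies
\[
\re V(z)\ge\EE[G(F)\xi(z)]\quad(z\in\DD^n),\qquad\|V\|_\al\le C_0\|F\|_\al .
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) We first show that a vector-valued holomorphic function $u$ on $\DD^d$, $d\le n$, satisfies
\begin{equation}\label{holmax}
\EE\sup_{R_1\times\dots\times R_d}|u|^2\lesssim\|u\|_\al^2 .
\end{equation}
With $Du=\prod_{j\le d}(1+z_j\partial_j)u$, we have
\[
u(z)=\int_{[0,1]^d}(Du)(t_1z_1,\dots,t_dz_d)\,dt .
\]
The set of $t_j\in[0,1]$ with $t_jz_j\in\Delta_Q$ has length at most $|Q|$, and it is empty unless $Q\supset Q(z_j)$. Hence $|u(z)|\le Ia(Q(z_1),\dots,Q(z_d))$, where
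\[
a(Q)=|Q_1|\cdots|Q_d|\sup_{\Delta_{Q_1}\times\dots\times\Delta_{Q_d}}|Du| .
\]
The $|Q|/4$-neighborhoods of the boxes $\Delta_Q$ have bounded overlap, and $1-|z|\asymp|Q|$ on them. The sub-mean value property of $|Du|^2$ and \eqref{norm} thus give $\|a\|^2\lesssim\int|Du|^2dm_{[d]}\lesssim\|u\|_\al^2$. Now \eqref{holmax} follows from Lemma \ref{treemax}.

The variable $\xi_S(z_S)$ has mean one and is independent of $R_{S^c}$. Applying \eqref{holmax} in the variables $S^c$, and then \eqref{fubini}, we obtain
\[
\EE\,G_S(F)^2\lesssim\sum_{A\subset S}\int_{\DD^S}\|\partial_AF(z_S,\cdot)\|_\al^2\,dm_S\lesssim\|F\|_\al^2 .
\]

(2) The integrand vanishes off $R$. On $R$, bound $N_{S_i}F_i$ by its supremum over $z_{S_i^c}\in R_{S_i^c}$, which depends on $z_{S_i}$ alone. Since $\xi\,dm=\prod_i\xi_{S_i}dm_{S_i}$, the resulting integral equals $\prod_iG_{S_i}(F_i)^2$.

(3) Let $v(z)=\EE[G(F)\xi(z)]$. For finitely supported $\mu\ge0$, the Cauchy--Schwarz inequality, (1) and \eqref{moments} give
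\[
\sum_z\mu_zv(z)=\EE\Bigl[G(F)\sum_z\mu_z\xi(z)\Bigr]\lesssim\|F\|_\al\Bigl(\sum_{z,\zeta}\mu_z\mu_\zeta|L(z,\zeta)|\Bigr)^{1/2}.
\]
Apply Lemma \ref{majorant}.
\end{proof}

To divide by $V$, we need it to control its own derivatives as well as those of $F$. We arrange this by an iteration in the manner of Rubio de Francia.

\begin{proof}[Proof of Theorem \ref{factorthm}]
Let $V_0=(F,\|F\|_\al)$, a function with values in $\CC^{r+1}$. Given $V_j$, let $V_{j+1}$ be the scalar function obtained from it by Proposition \ref{random}(3). Then $\|V_j\|_\al\le\sqrt2\,C_0^j\|F\|_\al$. With $\varepsilon=1/(2C_0)$, put
\[
V=\sum_{j\ge0}\varepsilon^jV_{j+1},\qquad Y=\sum_{j\ge0}\varepsilon^jG(V_j).
\]
We have $\|V\|_\al\lesssim\|F\|_\al$, and $Y$ is almost surely finite by Proposition \ref{random}(1). Moreover,
\[
Y\ge\|F\|_\al>0,\qquad G(F)\le Y,\qquad G(V)\le Y/\varepsilon,\qquad \re V(z)\ge\EE[Y\xi(z)] .
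\]
In particular $\re V\ge\|F\|_\al$. Since $|F(z)|\xi(z)\le G(F)\xi(z)$, we also have $\re V\ge|F|$. This proves (1).

For fixed $z$, the measure $\xi(z)\,d\PP$ is a probability measure. By Jensen's inequality,
\[
|V(z)|^{-2k}\le\bigl(\EE[Y\xi(z)]\bigr)^{-2k}\le\EE\bigl[Y^{-2k}\xi(z)\bigr],\qquad k\ge0 .
\]
Let $g\in\Dal$, and let $[n]$ be the disjoint union of $S_0,\dots,S_k$, where $k\le n$. Since $G(U)\lesssim Y$, Tonelli's theorem and Proposition \ref{random} give
\begin{equation}\label{key}
\begin{aligned}
\int_{\DD^n}(N_{S_0}g)^2\prod_{i=1}^k\frac{(N_{S_i}U)^2}{|V|^2}\,dm
&\le\EE\Bigl[Y^{-2k}\int_{\DD^n}(N_{S_0}g)^2\prod_{i=1}^k(N_{S_i}U)^2\,\xi\,dm\Bigr]\\
&\le\EE\bigl[Y^{-2k}G(g)^2G(U)^{2k}\bigr]\lesssim\|g\|_\al^2 .
\end{aligned}
\end{equation}
By the product and chain rules, $\partial_A(g\cdot\Theta\circ U)$ is a sum of a bounded number of terms
\[
\partial_{A_0}g\cdot\Theta^{(k)}(U)[\partial_{S_1}U,\dots,\partial_{S_k}U].
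\]
Here $A$ is the disjoint union of $A_0$ and the nonempty sets $S_1,\dots,S_k$. Put $S_0=[n]\setminus(S_1\cup\dots\cup S_k)$, which contains $A_0$. The squared norm of such a term is at most $B^2$ times the integrand on the left of \eqref{key}. By \eqref{norm}, this proves (3).

For (2), apply (3) to $\Theta(a,v)=a/v$, where $a\in\CC^r$ and $v\in\CC\setminus\{0\}$. Its $k$th derivative has norm at most $2\,k!\,|v|^{-k}$ when $|a|\le|v|$. Finally, (3) applies to $\Theta(a,v)=1/v$ because $|V|\ge\|F\|_\al$.
\end{proof}

\section{Commutant lifting and Pick's problem}\label{lifting}

We prove a vector-valued form of item (2) of the main theorem, which we will need in Section \ref{sequences}.

\begin{thm}\label{liftthm}
Let $\cE$ be a Hilbert space, $\cM\subset\Dal\otimes\cE$ an invariant subspace, and $\pi$ the quotient map. Let $X\colon\Dal\to(\Dal\otimes\cE)/\cM$ be a bounded operator that intertwines the shifts. Then there is an $\cE$-valued multiplier $\Phi$ such that
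\[
Xg=\pi(g\Phi)\quad(g\in\Dal),\qquad\|\Phi\|_M\lesssim\|X\| .
\]
\end{thm}

The principle that factorization leads to interpolation goes back to \cite{Sar}; see also \cite{DH}. We use a minimax form of it.

\begin{proof}
Assume $\|X\|=1$, and let
\[
\cU=\{u\in\Dal\otimes\cE:\pi u=X1\}.
\]
We claim that there is $C_1=C_1(n,\al)$ such that, for any polynomials $f_1,\dots,f_r$, not all zero, some $u\in\cU$ satisfies
\begin{equation}\label{average}
\sum_i\|f_iu\|_\al^2\le C_1\sum_i\|f_i\|_\al^2 .
\end{equation}
Apply Theorem \ref{factorthm} to $F=(f_1,\dots,f_r)$. Choose $h\in\Dal\otimes\cE$ with $\pi h=XV$ and $\|h\|_\al\le\|V\|_\al$, and put $u=h/V$. Since $1/V$ is a multiplier and $X$ intertwines multipliers, we have $\pi u=V^{-1}XV=X1$. Expanding $h$ in an orthonormal basis of $\cE$, we get
\[
\sum_i\|f_iu\|_\al^2=\sum_i\|(f_i/V)h\|_\al^2\le\|F/V\|_M^2\|h\|_\al^2\lesssim\|F\|_\al^2 .
\]
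This proves the claim.

For a polynomial $f$ of norm one, let
\[
\cU_f=\{u\in\cU:\|fu\|_\al^2\le2C_1\}.
\]
Suppose that $\cU_{f_1}\cap\dots\cap\cU_{f_r}$ is empty. Then the convex set
\[
\{x\in\RR^r:\text{some }u\in\cU\text{ has }\|f_iu\|_\al^2\le x_i\text{ for all }i\}
\]
is disjoint from $(-\infty,2C_1)^r$. A separating hyperplane gives numbers $t_i\ge0$ with $\sum t_i=1$ and $\sum t_i\|f_iu\|_\al^2\ge2C_1$ for all $u\in\cU$. This contradicts \eqref{average} for the polynomials $\sqrt{t_i}f_i$.

So the closed convex sets $\cU_f$ have the finite intersection property. The one with $f=1$ is bounded, so by weak compactness they have a common element $\Phi$. For every polynomial $f$ we then have $\|f\Phi\|_\al^2\le2C_1\|f\|_\al^2$ and $\pi(f\Phi)=fX1=Xf$. Both relations extend to $\Dal$ by density.
\end{proof}

\begin{proof}[Proof of items (1) and (2) of the main theorem]
For (2), identify $\cM^\perp$ with $\Dal/\cM$, and apply Theorem \ref{liftthm} with $\cE=\CC$ to the operator $X\pi$.

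For (1), let $\cM$ consist of the functions that vanish on $Z$. Then $\cM^\perp$ is the closed span of the $K_z$, $z\in Z$. The hypothesis says that $X^*K_z=\overline{y(z)}K_z$ defines a contraction $X^*$ on $\cM^\perp$. It commutes with the adjoints of the shifts, so (2) applies to $X$. The resulting multiplier satisfies $\overline{\phi(z)}K_z=X^*K_z$, so $\phi=y$ on $Z$.
\end{proof}

\begin{ex}
When $n\ge2$, the constant in (2) cannot be $1$. Let $\cM^\perp$ be the span of $1,z_1,z_2,z_1z_2$, and let $X$ be the compression of multiplication by $p=z_1+z_2$. A direct computation gives $\|X\|^2=\|p\|_\al^2=2^{1+\al}$. Any lifting $\phi$ lies in $p+\cM$ and has $\|\phi\|_M\ge\|\phi\|_\al$. So $\|\phi\|_M=\|X\|$ forces $\phi=p$. However,
\[
\|p\|_M^2\ge\frac{\|p^2\|_\al^2}{\|p\|_\al^2}=2^{1+\al}+(3/2)^\al .
\]

Nor can $\Dal$ be made into a complete Pick space by an equivalent norm in which the monomials are orthogonal. The normalized kernel would have the form $(1-\sum_{k\ne0}b_kz^k\bar\zeta^k)^{-1}$ with $b_k\ge0$ and $\sum b_k\le1$; see \cite{AMBook}. Since $K(z,z)$ is unbounded on each coordinate axis, the $b_k$ along each of the $n$ axes would already sum to $1$. $\hfill\blacklozenge$
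\end{ex}

\section{Interpolating sequences}\label{sequences}

With Theorem \ref{liftthm} and Lemma \ref{colrow} in place of the complete Pick property, we can follow the strategy of \cite{AHMR19}. As in that paper, we use the Feichtinger conjecture. By \cite{CCLV}, it is a consequence of the solution of the Kadison--Singer problem in \cite{MSS}.

\begin{thm}[Marcus--Spielman--Srivastava]\label{feich}
Let $(e_i)$ be unit vectors in a Hilbert space such that $\sum_i|\langle f,e_i\rangle|^2\le C\|f\|^2$ for all $f$. Then $(e_i)$ can be partitioned into finitely many Riesz sequences.
\end{thm}

\begin{proof}[Proof of item (3) of the main theorem]
(a)$\Rightarrow$(b). By the open mapping theorem, there is $B$ such that every choice of signs $\epsilon_\lambda=\pm1$ is interpolated by a multiplier of norm at most $B$. Its adjoint sends $e_\lambda$ to $\epsilon_\lambda e_\lambda$. Hence the norms of the finite sums $\sum c_\lambda e_\lambda$ and $\sum\epsilon_\lambda c_\lambda e_\lambda$ agree up to the factor $B$. Averaging their squares over the signs shows that $(e_\lambda)$ is a Riesz sequence.

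(b)$\Rightarrow$(c). The upper Riesz bound is equivalent to the Carleson condition. The lower bound, applied to pairs, gives weak separation.

(c)$\Rightarrow$(a). By Theorem \ref{feich}, $Z$ is a disjoint union of sets $Z_1,\dots,Z_r$, each interpolating for $\Dal$. Fix $i$. Let $\cE=\ell^2(Z_i)$, with standard basis $(\delta_\lambda)$, and let $\cM\subset\Dal\otimes\cE$ consist of the functions vanishing on $Z_i$. Restriction identifies $(\Dal\otimes\cE)/\cM$, up to equivalence of norms, with the space of all $x\colon Z_i\to\cE$ such that $\sum|x(\lambda)|^2/K(\lambda,\lambda)<\infty$. So the formula
\[
(Xg)(\lambda)=g(\lambda)\delta_\lambda,\qquad\lambda\in Z_i,
\]
defines a bounded operator that intertwines the shifts. Theorem \ref{liftthm} gives a multiplier $(\phi_\lambda)_{\lambda\in Z_i}$ such that $\phi_\lambda(\lambda)=1$ and $\phi_\lambda=0$ on $Z_i\setminus\{\lambda\}$. Doing this for each $i$, we obtain an $\ell^2(Z)$-valued multiplier $(\phi_\lambda)_{\lambda\in Z}$.

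Choose $c>0$ with $|\langle e_\lambda,e_{\lambda'}\rangle|^2\le1-c^2$ for all distinct $\lambda,\lambda'\in Z$. The values $c$ at $\lambda$ and $0$ at $\lambda'$ then satisfy the Pick condition. By item (1), there are multipliers $\theta_{\lambda,\lambda'}$ of uniformly bounded norm that equal $1$ at $\lambda$ and $0$ at $\lambda'$. For $\lambda'\in Z_j$, put
\[
\eta_{\lambda'}=\prod_{i\ne j}\Bigl(1-\sum_{\lambda\in Z_i}\theta_{\lambda,\lambda'}\phi_\lambda^2\Bigr).
\]
This function equals $1$ at $\lambda'$ and vanishes on $Z\setminus Z_j$. By Lemma \ref{colrow}, its multiplier norm is bounded independently of $\lambda'$. Given a bounded function $y$ on $Z$, the same lemma shows that
\[
\phi=\sum_{\lambda\in Z}y(\lambda)\,\eta_\lambda\phi_\lambda^2
\]
is a multiplier. By construction, $\phi=y$ on $Z$.
\end{proof}

The following result completes the proof of the main theorem.

\begin{thm}
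If $\al<1-1/n$, then items (1), (2) and (3) of the main theorem fail.
\end{thm}

\begin{proof}
The function $\prod_j(1-z_j\bar\zeta_j)^{\al-1}$ is still the reproducing kernel for an equivalent norm on $\Dal$. On the diagonal disk $\{(\lambda,\dots,\lambda):\lambda\in\DD\}$ it restricts to $(1-\lambda\bar\lambda')^{-s}$, where $s=n(1-\al)>1$. This is the kernel of a weighted Bergman space. For such a space there is $\rho>0$ such that every sequence with mutual hyperbolic distances at least $\rho$ is interpolating \cite{Roc,Seip}. Take a maximal such sequence $\Lambda$. Its image $Z$ in the diagonal is interpolating for $\Dal$.

The hyperbolic disks of radius $\rho$ about the points of $\Lambda$ cover $\DD$, and $\int_\DD(1-|z|)^{-1}dA=\infty$. Hence $\sum_{\lambda\in\Lambda}(1-|\lambda|)=\infty$. Let $y$ equal $c>0$ at one point of $Z$ and $0$ at the others. Multipliers are bounded, so by the Blaschke condition none of them interpolates $y$. Thus (3) fails. Since $(e_\lambda)_{\lambda\in Z}$ is a Riesz sequence, $e_\lambda\mapsto y(\lambda)e_\lambda$ defines a contraction when $c$ is small. So $y$ satisfies the Pick condition, and (1) fails. We saw in Section \ref{lifting} that (2) implies (1), so (2) fails too.
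\end{proof}

\section{Cyclicity and sets of capacity zero}\label{cyclic}

Theorem \ref{factorthm} also gives information about cyclic functions that are not polynomials. Extend $|L|$ continuously to pairs of points of the closed polydisk, with values in $(0,\infty]$. A compact set $E\subset\TT^n$ has \emph{$\al$-capacity zero} if the energy $\iint|L|\,d\mu\,d\mu$ is infinite for every probability measure $\mu$ on $E$. For $n=2$, this agrees with the notion used in \cite{BCLSS,BKKLSS}.

\begin{thm}\label{cyclicthm}
Let $1-1/n<\al\le1$ and $f,g\in\Dal$.
\begin{enumerate}
\item If $|g|\le|f|$ on $\DD^n$ and $g$ is cyclic, then $f$ is cyclic.
\item If $fg\in\Dal$, then $fg$ is cyclic if and only if both $f$ and $g$ are. In particular, $f$ is cyclic if $1/f\in\Dal$.
\item A compact set $E\subset\TT^n$ has $\al$-capacity zero if and only if some cyclic function tends to zero, along every approach from $\DD^n$, at each point of $E$.
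\end{enumerate}
\end{thm}

Items (1) and (2) answer the polydisk versions of questions of Brown and Shields \cite{BS}. For the Dirichlet space of the disk, see Richter and Sundberg \cite{RS}. The use of a power of $g$ in the proof of (1) follows \cite{APRS}. Item (3) extends a theorem of Brown and Cohn \cite{BC}, although we do not claim continuity on the closed polydisk. It does not say that every outer function with such a zero set is cyclic, which is false already in one variable \cite{CFG}.

\begin{proof}
If $\psi$ is a cyclic multiplier and $h$ is cyclic, then $\psi h$ is cyclic, because $[\psi h]\supset\psi[h]\ni\psi$. For (1) and (2) we may assume $(f,g)\neq0$. Apply Theorem \ref{factorthm} to $F=(f,g)$, and consider the multipliers $\phi=f/V$ and $\psi=g/V$. We have $\phi=V^{-1}f\in[f]$ and $f=\phi V\in[\phi]$. So $[f]=[\phi]$, and likewise $[g]=[\psi]$.

(1) As $g$ is cyclic, neither $g$ nor $f$ vanishes in $\DD^n$. Let $\Theta(a,b,v)=b^{n+1}a^{-1}v^{-n}$. Where $0<|b|\le|a|\le|v|$, its derivatives of order $k\le n$ are $\lesssim|v|^{-k}$. By Theorem \ref{factorthm}(3), the function $\Theta(f,g,V)=\psi^{n+1}/\phi$ is a multiplier. Hence $[\phi]$ contains the cyclic function $\psi^{n+1}$.

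(2) If $f$ and $g$ are cyclic, then so is $\phi\psi=V^{-2}fg$, and this function lies in $[fg]$. If $fg$ is cyclic, then so is $V^{-1}fg=\psi f=\phi g$, and this function lies in both $[f]$ and $[g]$.

(3) Suppose that $E$ is nonempty and has capacity zero. Let $E_t=\{z\in\DD^n:\dist(z,E)<t\}$, and let $c(t)$ be the infimum of the energies of finitely supported probability measures on $E_t$. Energy is weak-$*$ lower semicontinuous, so $c(t)\to\infty$ as $t\to0$. Lemma \ref{majorant} applies to $v=\mathbf 1_{E_t}$ with $B=c(t)^{-1/2}$. Summing the resulting functions along a sequence $t_j\to0$ with $\sum c(t_j)^{-1/2}<\infty$, we get $h\in\Dal$ whose real part tends to infinity at $E$. Apply Theorem \ref{factorthm} to $F=h$. The cyclic function $1/V$ tends to zero at $E$.

The converse is the argument of \cite{BCLSS}. Let $\mu$ be a probability measure of finite energy on $E$. For $\zeta,\zeta'\in\TT^n$ and $0<\rho<1$ we have $|L(\rho\zeta,\rho\zeta')|\lesssim|L(\zeta,\zeta')|$. So the functionals $\ell_\rho(u)=\int u(\rho\zeta)\,d\mu(\zeta)$ are uniformly bounded on $\Dal$. If $h\in\Dal$ tends to zero at $E$, then $\ell_\rho(1-ph)\to1$ as $\rho\to1$, for every polynomial $p$. Thus $1\notin[h]$.
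\end{proof}

\begin{ex}
Item (3) fails when $0<\al\le1-1/n$, including the endpoint. On the circle $E=\{(\zeta,\dots,\zeta):\zeta\in\TT\}$, the energy kernel is $|\zeta-\zeta'|^{-n(1-\al)}$. Since $n(1-\al)\ge1$, the set $E$ has $\al$-capacity zero. By the maximum principle, a holomorphic function that tends to zero at $E$ vanishes on the diagonal disk, so it is not cyclic. $\hfill\blacklozenge$
\end{ex}

\end{document}
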